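\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sk}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\F}{\mathfrak{F}}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sine}{Sine}

\begin{document}
\title[Universality of characteristic polynomials]
{Universality of averages of characteristic polynomials for all $\beta$}
\author{Claude}
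\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that averages of products and ratios of an even number of
characteristic polynomials have a universal bulk scaling limit for every
$\beta>0$. The potential needs to be twice continuously differentiable only
near the reference point, and the equilibrium measure may have any number of
cuts. For $\beta=1,4$ this confirms the prediction of Borodin and Strahov that
their pfaffian limits hold beyond Gaussian weights. For one-cut polynomial
potentials the normalization is computed explicitly.

The proof rests on a uniqueness theorem for the bulk loop equations, previously
known for rational $\beta$. We attach independent Gamma weights to the
particles and show that the loop equations become the forward equation of a
Riccati diffusion.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
Fix $\beta>0$ and put $\theta=\beta/2$. Consider $n$ particles on the real line
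with joint density
\begin{equation}\label{ens}
\frac1{n!\,C_n}\prod_{j<l}|x_j-x_l|^\beta\prod_j\varpi(x_j),\qquad
\varpi(x)=e^{-\theta NV_N(x)}.
\end{equation}
We write $\langle\cdot\rangle_n$ for the average and omit the index when $n=N$.
Let $D(x)=\prod_j(x-x_j)$. The characteristic polynomial of the underlying
random matrix is $D$ for $\beta=1,2$ and $D^2$ for $\beta=4$. This paper is
about the averages
\begin{equation}\label{avg}
\left\langle\frac{D(z_1)\cdots D(z_k)}{D(w_1)\cdots D(w_m)}\right\rangle
\end{equation}
when all arguments lie within $O(1/N)$ of a point $E$ in the bulk.

Borodin and Strahov \cite{BS} found exact formulas for these averages when
$\beta=1,2,4$, and deduced the scaling limit for Gaussian weights at $E=0$.
They left two questions open. Are the limits for $\beta=1,4$ independent of
the potential, as they are for $\beta=2$ (Refs.~\cite{SF,BrS})? Does a limit
exist for other $\beta$, at least when $k=m$ and all $w_j$ lie in one
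half-plane, where their three answers coincide?

Later work at general $\beta$ has mostly concerned solvable weights.
Desrosiers and Liu \cite{DL} treated products ($m=0$) for the classical
weights. Valk\'o and Vir\'ag \cite{VV2} constructed the stochastic zeta
function $\zeta_\beta$, and answered the second question for $\zeta_\beta$ and
for the circular ensemble. Lambert and Paquette \cite{LP} proved convergence in
law of ratios to $\zeta_\beta$ for the Gaussian weight. Joint moments on the
circle were found by Assiotis and Najnudel \cite{AN} and by Chhaibi, M\'eliot,
Najnudel and Nikeghbali \cite{CMNN}. For general potentials the local point
process is known to be universal under various hypotheses, see
Refs.~\cite{BEY,Sh,BH}. This does not determine \eqref{avg}: when $k\neq m$,
the leading contribution comes from configurations of polynomially small
probability.

Our goal is to answer both questions for all $\beta>0$, at every bulk point,
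and for a wide class of potentials.

\subsection{The results: universality}
We make the following assumptions.
\begin{itemize}
\item[(A1)] There is a continuous $V$ with $V(x)/\log|x|\to\infty$ as
$|x|\to\infty$, such that $\sup_x|V_N-V|/(1+|V|)\to0$.
\item[(A2)] $V_N\to V$ in $C^2$ on an open interval $I\ni E$.
\item[(A3)] Near $E$ the equilibrium measure $\mu$ of $V$ has a density
$\rho$, which is continuous at $E$ and satisfies $\rho(E)>0$.
\end{itemize}
Fixed weights $e^{-Q(x)}$, with $Q$ a polynomial of even degree and positive
leading coefficient, are included after rescaling. Set
$$
\sigma=\pi N\rho(E),\qquad v=\frac{NV_N'(E)}{2\sigma},\qquad
\D_N(z)=e^{-vz}D(E+z/\sigma).
$$
By an \emph{observable} we mean a finite product
$$
\Ob(f)=\frac{f(z_1)\cdots f(z_k)}{f(w_1)\cdots f(w_m)}\prod_j|f(a_j)|^{\gamma_j},
$$
where $k-m$ is even, $w_j\notin\R$, $\gamma_j\in\R$, and $a_j\notin\R$ whenever
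$\gamma_j<0$. Its \emph{degree} is $\gamma=k-m+\sum\gamma_j$. Let
$\zeta(z)=\zeta_\beta(2z)$. The zeros of $\zeta$ form the $\Sine_\beta$ process
with intensity $1/\pi$.

\begin{thm}\label{main}
Let $\beta>0$ and assume (A1)--(A3). For every observable $\Ob$ of degree
$\gamma$,
$$
\lim_{N\to\infty}\frac{\langle\Ob(\D_N)\rangle}{\langle|\D_N(i)|^\gamma\rangle}
=\F_\beta(\Ob):=\lim_{L\to\infty}
\frac{\E\bigl[\Ob(\zeta)\,|\zeta(iL)|^{-\gamma}\bigr]}
{\E\bigl[|\zeta(i)|^\gamma\,|\zeta(iL)|^{-\gamma}\bigr]}.
$$
Both limits exist and are finite. The convergence in $N$ is locally uniform in
the points $z_j,w_j,a_j$.
\end{thm}

For $\gamma=0$ no normalization is needed, and the limit is $\E\,\Ob(\zeta)$.
When all $w_j$ lie in one half-plane, the expectation
$\E\prod\zeta(z_j)/\zeta(w_j)$ is computed in \cite[Theorem 4]{VV2}. This gives
the answer to the second question.

\begin{cor}
If $\pm\Img w_j>0$ for all $j$, then for every $\beta>0$
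$$
\Bigl\langle\prod_{j=1}^k\frac{\D_N(z_j)}{\D_N(w_j)}\Bigr\rangle\longrightarrow
\exp\Bigl(\mp i\sum_{j=1}^k(z_j-w_j)\Bigr).
$$
\end{cor}

\subsection{The results: normalization}
When the degree is a multiple of $\beta$, the denominator in Theorem
\ref{main} is a ratio of partition functions up to explicit factors.

\begin{thm}\label{part}
Assume (A1)--(A3). For every $n\in\mathbb Z$ there is $\kappa\in(0,\infty)$,
depending only on $\beta$ and $n$, such that
$$
\langle|\D_N(i)|^{\beta n}\rangle\sim
\kappa\,\frac{C_{N+n}}{C_N}\,\varpi(E)^{-n}\,\sigma^{n+\beta n(n-1)/2}.
$$
Moreover, the correlation functions of the points $\sigma(x_j-E)$ converge
locally uniformly to those of $\Sine_\beta$.
\end{thm}

We can now answer the first question. For $\beta=1$ put
$(d,p,\tau)=(D,2,\sigma)$, and for $\beta=4$ put $(d,p,\tau)=(D^2,1,2\sigma)$.
Let
$$
\Pi(z,w)=\frac{\prod_{j,l}(z_j-w_l)}{\prod_{j<l}(z_j-z_l)\prod_{j<l}(w_j-w_l)}.
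$$
Let $\Sk$ be the skew-symmetric matrix of Ref.~\cite{BS}, indexed by
$z_1,\dots,z_k,w_1,\dots,w_m$. Its mixed entries are
$\Sk(z,w)=e^{\pm i(w-z)}/(z-w)$ for $\pm\Img w>0$, and $\Sk(w,w')=0$ if $w,w'$
lie in one half-plane. The remaining entries, with $\Img w>0>\Img w'$, are
\begin{align*}
\beta=1:&\quad \Sk(z,z')=-\frac1\pi\,\partial_z\frac{\sin(z-z')}{z-z'},&
\Sk(w,w')&=2\pi i\int_1^\infty e^{i(w-w')t}\,\frac{dt}t,\\
\beta=4:&\quad \Sk(z,z')=\frac1\pi\int_0^1\sin((z-z')t)\,\frac{dt}t,&
\Sk(w,w')&=2\pi i\,\partial_w\frac{e^{i(w-w')}}{w-w'}.
\end{align*}

\begin{cor}[orthogonal and symplectic cases]\label{pf}
Assume (A1)--(A3). Let the points be distinct, $w_j\notin\R$, and $k-m=2S$.
Then
$$
\frac{C_N}{C_{N+pS}}\,\frac{(2\varpi(E)^p)^S}{\tau^{2S^2\pm S}}
\left\langle\frac{\prod_{j=1}^ke^{-vz_j}\,d(E+z_j/\tau)}
{\prod_{j=1}^me^{-vw_j}\,d(E+w_j/\tau)}\right\rangle
\longrightarrow\Pi(z,w)\Pf\Sk,
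$$
with the upper sign for $\beta=1$ and the lower sign for $\beta=4$. The size
$N$ may be even or odd.
\end{cor}

For one-cut potentials the normalization is explicit in every degree.

\begin{thm}\label{onecut}
Let $V_N=V$ be a polynomial with $\rho(x)=\pi^{-1}r(x)\sqrt{1-x^2}$ on
$[-1,1]=\operatorname{supp}\mu$, where $r$ is a polynomial without real zeros.
Let $|E|<1$, $U(z)=\int\log|z-x|\,d\mu(x)$, and
\begin{gather*}
\mathfrak m(E)=\Bigl(\frac1\beta-\frac12\Bigr)
\Bigl(\log\rho(E)-\int_{-1}^1\frac{\log\rho(x)\,dx}{\pi\sqrt{1-x^2}}\Bigr),\\
\mathcal N_N=\sigma^{\gamma^2/2\beta}\,e^{\gamma NU(E)+\gamma\mathfrak m(E)}.
\end{gather*}
For every $\gamma\in\R$ we have
$\langle|\D_N(i)|^\gamma\rangle\sim c_\beta(\gamma)\,\mathcal N_N$, where
$c_\beta(\gamma)\in(0,\infty)$ depends only on $\beta$ and $\gamma$. For
$\gamma\ge0$,
\begin{equation}\label{FH}
\lim_{N\to\infty}\frac{\langle|D(E)|^\gamma\rangle}{\mathcal N_N}
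=\lim_{n\to\infty}n^{-\gamma^2/2\beta}\prod_{j=0}^{n-1}
\frac{\Gamma(1+\theta j)\,\Gamma(1+\theta j+\gamma)}{\Gamma(1+\theta j+\gamma/2)^2}.
\end{equation}
\end{thm}

For $\beta=2$, formula \eqref{FH} is contained in Refs.~\cite{Kr,Ch}. For the
Gaussian weight and general $\beta$, asymptotics of this form were predicted in
Refs.~\cite{FF,LP}.

\subsection{The method: random weights}
The logarithmic derivative of $\D_N$ satisfies approximate loop equations.
Bourgade and Huang \cite{BH} proved that the limiting equations characterize
$\Sine_\beta$ when $\beta$ is rational, and conjectured that this holds for all
$\beta$. We prove the bulk case of their conjecture. The terms used in the
statement are defined in Section \ref{defs}.

\begin{thm}\label{uniq}
For every $\beta>0$, the loop equations without charges have exactly one
solution. It is the law of $-\zeta'/\zeta$.
\end{thm}

To prove this, we give each particle an independent Gamma weight. The weighted
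Stieltjes transform satisfies a closed second order equation. Along a ray
through the origin, this is the forward equation of a diffusion by M\"obius
maps, which forgets the fine structure of its initial condition. To treat
$\gamma\ne0$, we then regard $|\D_N(i)|^\gamma$ as a charge and show that it can
be neutralized at a large distance $L$ with an error $O(1/L)$.

Several ingredients have earlier sources. The moment bounds of Section
\ref{moments} follow Bourgade, Mody and Pain \cite{BMP}; see also \cite{BH}.
The weights are the spectral weights of the tridiagonal models \cite{DE}, and
the weighted transform appears in Ref.~\cite{NV}. The diffusion is a form of the
Brownian carousel \cite{VV1,KS}. Proposition \ref{weighted} resembles the
passage from BPZ to Knizhnik--Zamolodchikov equations in Ref.~\cite{RT}. A
related uniqueness theorem, for stationary finite energy solutions of the DLR
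equations, was proved by Assiotis \cite{As}.

\subsection{Final remarks}
Theorem \ref{main} assumes that $k-m$ is even, as do the limit theorems of
Ref.~\cite{BS}. For odd $k-m$ the average involves the parity of the number of
particles to the right of $E$, and we do not obtain its leading term. We also
give no rate of convergence. For general $\beta$ the limit $\F_\beta$ is
expressed through $\zeta_\beta$, and we do not claim a closed formula.

\section{Loop equations}

\subsection{Definitions}\label{defs}
Let $\M$ be the set of Nevanlinna functions
\begin{equation}\label{nev}
s(z)=b+cz+\sum_j\Bigl(\frac1{\lambda_j-z}-\frac{\lambda_j}{1+\lambda_j^2}\Bigr),
\qquad b\in\R,\quad c\ge0,
\end{equation}
where the $\lambda_j$ are real, repetitions are allowed, and
$\sum(1+\lambda_j^2)^{-1}<\infty$. We use locally uniform convergence on
$\C\setminus\R$. The following facts are standard. The sets $\{|s(i)|\le K\}$
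are compact. The measure $\sum\delta_{\lambda_j}$ depends continuously on $s$
in the vague topology. On each compact subset of $\C\setminus\R$ we have
$|s|\le C|s(i)|$.

Every $s\in\M$ equals $-\xi'/\xi$ for a real entire function $\xi$ with
$|\xi(i)|=1$, unique up to sign. Since $|\xi(x+iy)|$ increases with $|y|$,
Vitali's theorem shows that $\pm\xi$ depends continuously on $s$. Hence an
observable $\Ob(\xi)$ is jointly continuous in $s$ and in its points, and
\begin{equation}\label{obsbound}
|\Ob(\xi)|\le\exp(C|s(i)|)
\end{equation}
locally uniformly in the points.

For any function $g$ write $g[x,y]=(g(x)-g(y))/(x-y)$, with $g[x,x]=g'(x)$. If
$y=\Img z>0$ and $a\notin\R$, then
\begin{equation}\label{elem}
|s'(z)|\le\frac{|s(z)|}y,\qquad |s[z,a]|\le\frac{2(|s(z)|+|s(a)|)}y,\qquad
\sum_j\frac1{|\lambda_j-z|^3}\le\frac{|s(z)|}{y^2}.
\end{equation}
These follow from $c+\sum|\lambda_j-z|^{-2}=\Img s(z)/y$. For the middle bound,
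use the Cauchy--Schwarz inequality if $|\Img a|\ge y/2$, and $|z-a|\ge y/2$
otherwise.

A \emph{test function} is $A=F(\ell_1,\dots,\ell_n)$. Here
$\ell_j=\int s\,d\alpha_j$ for complex measures $\alpha_j$ with compact support
in $\C\setminus\R$, and $F$ is smooth in the real sense, with $F$ and
$\nabla F$ of polynomial growth. As $\overline{s(a)}=s(\bar a)$, the rules
\begin{equation}\label{Xz}
X_zs(a)=-\partial_as[z,a]=\frac{s'(a)}{z-a}-\frac{s(z)-s(a)}{(z-a)^2},\qquad
\mathsf Ts(a)=s'(a)
\end{equation}
define derivations $X_z$ and $\mathsf T$ on test functions. On functions
$s=v+\sum(\lambda_j-\cdot)^{-1}$ with finitely many poles,
$X_z=\sum_j(\lambda_j-z)^{-1}\partial_{\lambda_j}$.

A \emph{charge} $\nu$ is a finite real combination of point masses in
$\C\setminus\R$ that is invariant under conjugation. Put
$$
B_\nu(z)=\theta(s(z)^2+1)+(1-\theta)s'(z)-\int s[z,a]\,\nu(da).
$$

\begin{defn}
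A probability law on $\M$ \emph{solves the loop equations with charge $\nu$} if
$|s(i)|$ has all moments and
\begin{equation}\label{loop}
\E[X_zA]=\E[B_\nu(z)A]
\end{equation}
for all $z\notin\R$ and all monomials $A=s(a_1)\cdots s(a_n)$, $n\ge0$.
\end{defn}

For $\nu=0$ this is the bulk hierarchy of Ref.~\cite{BH}.

\subsection{Moment bounds}\label{moments}
We write $\|\cdot\|_p$ for the norm in $L^p$ of the probability law at hand.

\begin{lem}\label{bounds}
Consider a solution with charge $\nu$, where $\nu$ has total variation at most
$K$ and is supported in $|\Img a|\ge\delta$, with $0<\delta\le1$. There is
$C=C(\beta,K,\delta)$ such that for $p\ge1$ and $y=\Img z\ge\delta$,
\begin{equation}\label{ll}
\|s(z)\|_p\le C\sqrt p,\qquad \|s(z)-i\|_p\le Cp/y.
\end{equation}
Moreover $c=0$ almost surely in \eqref{nev}, and \eqref{loop} holds for all
test functions and for $A=\exp\int s\,d\alpha$.
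\end{lem}

\begin{proof}
Let $p$ be an integer and $Q=s(z)^2+1$. Let $\Lambda$ be the largest of $1$ and
the norms $\|s(a)\|_{2p}$, where $a$ is $z$ or an atom of $\nu$. By
\eqref{elem}, $|X_zQ|$ and $|X_z\bar Q|$ are at most $2|s(z)|^2/y^2$, and
$\|B_\nu(z)-\theta Q\|_{2p}\le C\Lambda/y$. Lemma \ref{holder} of the Appendix
gives
$$
\|s(z)^2+1\|_{2p}\le C\sqrt p\,\Lambda/y .
$$
The same estimate holds at each atom of $\nu$. Hence
$\Lambda^2\le1+C\sqrt p\,\Lambda/\delta$, so $\Lambda\le C\sqrt p$. Since
$|s(z)+i|\ge1$, we get \eqref{ll}. The inequality $\Img s(iy)\ge cy$ then forces
$c=0$.

By \eqref{ll}, $|s(i)|$ has all exponential moments. So \eqref{loop} passes to
polynomials in $\ell_j,\bar\ell_j$ by Fubini's theorem, and to exponentials by
summing the series. It then passes to compactly supported $F$ by Fourier
inversion, and to all test functions by a cutoff.
\end{proof}

By Cauchy's formula, \eqref{ll} also gives $\|s'(z)\|_p\le Cp/y^2$ for
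$y\ge2\delta$.

\subsection{The limit transition}\label{transition}
Put $\lambda_j=\sigma(x_j-E)$ and
$s_N=-\D_N'/\D_N=v+\sum_j(\lambda_j-\cdot)^{-1}$. To \emph{tilt} a law by a
positive function means to multiply by that function and normalize. Let
$P_N^\nu$ be the ensemble \eqref{ens}, with $n=N$, tilted by
$\exp\int\log|\D_N|\,d\nu$.

Under $P_N^\nu$ the empirical measure $\mu_N$ of the $x_j$ converges weakly to
$\mu$ in probability. Indeed, for the ensemble with potential $V$ a deviation
has probability at most $e^{-cN^2}$ \cite[Theorem 2.6.1]{AGZ}. The law
$P_N^\nu$ is the tilt of that ensemble by $\exp\sum h_N(x_j)$ with
$|h_N|\le o(N)(1+|V|)$. For small $\varepsilon$, the average of
$\exp(\varepsilon N\sum(1+|V(x_j)|))$ in that ensemble is at most
$e^{C\varepsilon N^2}$, by convexity in $\varepsilon$. The claim follows by the
Cauchy--Schwarz inequality. This is the only use of (A1), apart from the
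finiteness of the averages.

\begin{prop}\label{limit}
Under $P_N^\nu$ we have $\|s_N(i)\|_p\le C\sqrt p$ for all $p\ge1$ and all large
$N$. Every limit point of the law of $s_N$ solves the loop equations with
charge $\nu$.
\end{prop}

\begin{proof}
Take $\chi\in C_c^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ near $E$. Let
$g(\lambda)=\chi(E+\lambda/\sigma)/(\lambda-z)$ and $g_j=g(\lambda_j)$.
Integration by parts gives
$\E[\sum g_j\partial_{\lambda_j}A]=\E[\mathcal BA]$, where
\begin{equation}\label{ibp}
\mathcal B=-\theta\sum_{j,l}g[\lambda_j,\lambda_l]-(1-\theta)\sum_jg'(\lambda_j)
+\frac{\theta N}\sigma\sum_jV_N'(x_j)g_j-\int\sum_j\frac{g_j\,\nu(da)}{\lambda_j-a}.
\end{equation}
There are no boundary terms on the diagonals, because $\beta>0$. Set
$$
z_N=E+\frac z\sigma,\qquad r_w(x)=\frac{\chi(x)-1}{x-w},\qquad
h_N(x)=\frac{\chi(x)V_N'(x)-V_N'(E)}{x-E}.
$$
Substituting $g(\lambda)=(\lambda-z)^{-1}+\sigma^{-1}r_{z_N}(x)$, we find
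$\mathcal B=B_\nu(z)+R_N$ with
\begin{gather*}
R_N=\theta\Bigl(\frac{K_N}{\pi^2\rho(E)^2}-1-v^2\Bigr)+O(1/N),\\
K_N=\int h_N(x)\frac{x-E}{x-z_N}\,d\mu_N-\iint r_{z_N}[x,y]\,d\mu_N\,d\mu_N .
\end{gather*}
By (A2), $h_N$ converges uniformly to a bounded continuous function $h$. The
factor $(x-E)/(x-z_N)$ is bounded and tends to $1$ uniformly away from $E$, and
$\mu$ has no atom at $E$. So $K_N$ is bounded and converges in probability to
the real number $K=\int h\,d\mu-\iint r_E[x,y]\,d\mu\,d\mu$.

To find $K$, use the stationarity of the equilibrium measure:
$\iint f[x,y]\,d\mu\,d\mu=\int fV'\,d\mu$ for $f\in C_c^\infty(I)$. Take
$f=\chi/(x-w)$ with $w=E+i\eta$, and write $G_\mu(w)=\int(x-w)^{-1}d\mu$. As
$\eta\downarrow0$ we get
$$
\bigl(G_\mu(w)+V'(E)/2\bigr)^2\longrightarrow V'(E)^2/4-K .
$$
The limit is real, while $\Img G_\mu(w)\to\pi\rho(E)>0$. Therefore the limit
equals $-\pi^2\rho(E)^2$. This says that $R_N$, which is bounded, tends to zero
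in probability.

The field $\sum g_j\partial_{\lambda_j}$ obeys the bounds used for $X_z$ in
Lemma \ref{bounds}. The proof of that lemma, with the extra bounded term $R_N$,
gives $\Lambda^2\le C+C\sqrt p\,\Lambda$, which is the moment bound. Finally,
the two fields differ by $O(N^{-2})$ on $s_N(a)$. So \eqref{loop} holds in the
limit by uniform integrability.
\end{proof}

Nothing in this proof changes if $\sigma$ is multiplied by $1+o(1)$. In
particular, for fixed $j$ the results apply to $N+j$ particles with the same
weight $\varpi$ and the same $\sigma$ and $v$.

\begin{rem}\label{circle}
The circular $\beta$-ensemble is covered as well. In the variables
$x_j=\tan(\vartheta_j/2)$ it has weight $(1+x^2)^{-\theta(N-1)-1}$. For
$x=\tan(\vartheta/2)$,
\begin{equation}\label{cayley}
D^\circ(\vartheta):=\prod_j\bigl(1-e^{i(\vartheta-\vartheta_j)}\bigr)
=\mathrm{const}\cdot\frac{D(x)}{(1-ix)^N},\qquad
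|\mathrm{const}|=\frac{2^N}{|D(i)|}.
\end{equation}
Multiply the weight by $(1+x^2)^{-\gamma/2}$, where $\gamma\ge0$. Then (A2) and
(A3) hold with $V=\log(1+x^2)$, the Cauchy law $\mu$, $E=0$ and $\sigma=N$. If
$\nu$ has total mass $\gamma$, the density of $P_N^\nu$ with respect to the
circular ensemble lies between $e^{\pm CN\log N}$. The circular ensemble has
large deviations of speed $N^2$ \cite{HP}, so $\mu_N\to\mu$ under $P_N^\nu$.
Thus Proposition \ref{limit} holds for such $\nu$, and so does Theorem
\ref{main} in degree $\gamma$.
\end{rem}

\section{Uniqueness}
Throughout this section $s$ solves the loop equations with $\nu=0$.

\subsection{Translation invariance}
\begin{prop}\label{transl}
The law of $s(\cdot+x)$ does not depend on $x\in\R$.
\end{prop}

\begin{proof}
Put $Y_\eta=\eta(s(i\eta)-i)$. By \eqref{ll}, $Y_\eta$ is bounded in $L^2$, so
it converges weakly to some $Y$ along a sequence $\eta_n\to\infty$. Let $A$ be
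a test function. By \eqref{Xz} and \eqref{ll},
$i\eta X_{i\eta}A\to\mathsf TA$ in $L^1$, and
$i\eta B_0(i\eta)=-2\theta Y_\eta+O(1/\eta)$ in $L^2$. So \eqref{loop} gives
$$
\E[\mathsf TA]=-2\theta\,\E[YA].
$$
Take $A=\overline{Y_\eta}$. Then $|\mathsf TA|=\eta|s'(i\eta)|$, whence
$\E[Y\overline{Y_\eta}]=O(1/\eta)$. Along $\eta_n$ this yields $\E|Y|^2=0$.
Therefore $\E[\mathsf TA]=0$ for every test function. Translates of test
functions are test functions, so $\E A(s(\cdot+x))$ has zero derivative in $x$.
\end{proof}

\subsection{Random weights}
Let $\omega_j$ be independent Gamma variables with shape $\theta$ and mean $1$,
independent of $s$. Define
$$
M(z)=s(z)+\sum_j\frac{\omega_j-1}{\lambda_j-z}.
$$
Given $s$, the terms are independent and centered, and
$\sum|\lambda_j-z|^{-2}=\Img s(z)/\Img z$. So the series converges almost surely
and in every $L^p$. The function $M$ is a meromorphic Nevanlinna function with
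spectral measure $\sum\omega_j\delta_{\lambda_j}$. It has all moments, locally
uniformly off the real axis, and its law is translation invariant.

Fix distinct points $z_1,\dots,z_n$ in the upper half-plane. Put
$z_{n+l}=\bar z_l$ and $M_l=M(z_l)$, so that $M_{n+l}=\overline{M_l}$. Write
$\partial_l$, $1\le l\le2n$, for the Wirtinger derivative in $M_l$.

\begin{prop}\label{weighted}
Let $H$ be a smooth function of $M_1,\dots,M_n$, with $H$ and $\nabla H$ of
polynomial growth. For $z\notin\R$,
\begin{equation}\label{W}
\E[M'(z)H]=\E\Bigl[(1+M(z)^2)H-\frac1\theta\sum_{l=1}^{2n}
\frac{(M(z)-M_l)^2}{z-z_l}\,\partial_lH\Bigr].
\end{equation}
The $l$th term of the sum is zero when $z=z_l$.
\end{prop}

\begin{proof}
By Fourier inversion and a cutoff, it suffices to take $H=\exp\sum t_lM_l$ with
$t_{n+l}=-\bar t_l$. By continuity we may assume that $z\ne z_l$ for all $l$
and that $t$ is generic. Set
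$$
\varphi(\lambda)=\frac1\theta\sum_l\frac{t_l}{\lambda-z_l},\qquad
\kappa=\frac1{1-\varphi},\qquad u(\lambda)=\frac1{\lambda-z},\qquad g=u\kappa .
$$
The function $\varphi$ is purely imaginary on $\R$. So $g$ has no real poles,
and for generic $t$
$$
g(\lambda)=\sum_r\frac{c_r}{\lambda-a_r},\qquad\sum_rc_r=1 .
$$
Also, $-\theta\log(1-\varphi)$ is holomorphic near $\R\cup\{\infty\}$ and
vanishes at infinity. By Cauchy's formula it equals
$\int(\lambda-a)^{-1}\alpha(da)$, where $\alpha$ has compact support in
$\C\setminus\R$ and total mass $\sum t_l$. Put $\hat H=\exp\int s\,d\alpha$ and
$$
T=\frac1\theta\sum_lt_l\,\frac{(M(z)-M_l)^2}{z-z_l}.
$$
We claim that
\begin{equation}\label{claim}
\theta\,\E\bigl[(M'(z)-M(z)^2-1+T)H\,\big|\,s\bigr]
=\sum_rc_r\bigl(X_{a_r}\hat H-B_0(a_r)\hat H\bigr).
\end{equation}
The right side has mean zero by Lemma \ref{bounds}, so the claim implies
\eqref{W}.

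Since $c=0$ in \eqref{nev}, both sides of \eqref{claim} are limits of the same
expressions for truncations of the series for $s$ and $M$. We may therefore
assume that $s=v+\sum_j(\lambda_j-\cdot)^{-1}$ is a finite sum, with $v$ any
real constant. Write $u_j=u(\lambda_j)$, and similarly for the other functions.
Then $M(z)=v+\sum\omega_ju_j$ and
$H=\exp(v\sum t_l+\theta\sum\omega_j\varphi_j)$. The Gamma integral gives
$$
\E[H|s]=\hat H,\qquad \E[\omega_jH|s]=\kappa_j\hat H,\qquad
\E[\omega_j\omega_{j'}H|s]=(1+\delta_{jj'}/\theta)\,\kappa_j\kappa_{j'}\hat H .
$$
We have $M(z)-M_l=(z-z_l)\sum_j\omega_ju_j/(\lambda_j-z_l)$, and
$$
\frac{z-z_l}{(\lambda_j-z_l)(\lambda_{j'}-z_l)}=\frac1{\lambda_j-\lambda_{j'}}
\Bigl(\frac{\lambda_j-z}{\lambda_j-z_l}-\frac{\lambda_{j'}-z}{\lambda_{j'}-z_l}\Bigr).
$$
Together with $-u_ju_{j'}=u[\lambda_j,\lambda_{j'}]$, these give
$$
T-(M(z)-v)^2=\sum_{j,j'}\omega_j\omega_{j'}
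\frac{u_j(1-\varphi_{j'})-u_{j'}(1-\varphi_j)}{\lambda_j-\lambda_{j'}}
=\sum_{j,j'}\frac{\omega_j\omega_{j'}}{\kappa_j\kappa_{j'}}\,g[\lambda_j,\lambda_{j'}].
$$
Further, $M'(z)=\sum\omega_ju_j^2$, $u^2\kappa=-g'+g\kappa\varphi'$, and
$\partial_{\lambda_j}\hat H=\theta\kappa_j\varphi_j'\hat H$. Hence the left side
of \eqref{claim} equals
$$
\sum_jg_j\partial_{\lambda_j}\hat H+\Bigl(\theta\sum_{j,j'}g[\lambda_j,\lambda_{j'}]
+(1-\theta)\sum_jg_j'-2\theta v\sum_jg_j-\theta(1+v^2)\Bigr)\hat H .
$$
If $g$ is replaced by $(\lambda-a)^{-1}$, this expression becomes
$X_a\hat H-B_0(a)\hat H$. It is affine in $g$ and $\sum c_r=1$, so
\eqref{claim} follows.
\end{proof}

\subsection{A Riccati diffusion}\label{riccati}
Put $f=(M-i)/(M+i)$. Let $F$ be a smooth function of
$(f(z_1),\dots,f(z_n))$ on the closed polydisc. As a function of
$M_1,\dots,M_n$ it has bounded derivatives. With sums over $1\le j\le2n$,
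define the real vector fields
$$
\mathsf H=\sum M_j\partial_j,\quad
\mathsf K=\tfrac12\sum(1-M_j^2)\partial_j,\quad
\mathsf R=\tfrac12\sum(1+M_j^2)\partial_j,\quad
\mathsf D=\sum z_j(1+M_j^2)\partial_j .
$$
They are polynomial in the coordinates $f$. Since
$(1+M^2)\partial_M=2if\partial_f$, the field $\mathsf R$ generates the
simultaneous rotations of the discs. Expanding the squares gives
\begin{equation}\label{cas}
-\sum_{j<l}(M_j-M_l)^2\partial_j\partial_l=\mathsf H^2+\mathsf K^2-\mathsf R^2 .
\end{equation}

Apply \eqref{W} with $z=z_j$ and $H=\partial_jF$, and sum over $j$. The second
order terms cancel by antisymmetry. The left side is the derivative of $\E F$
under a common real shift of the points, which is zero. Thus
$\E[\mathsf RF]=0$ for all $F$. In other words, the law of
$(f(z_1),\dots,f(z_n))$ is rotation invariant. In particular
$\E[\mathsf R^2F]=0$.

Now apply \eqref{W} at the points $tz_l$, where $t>0$, with $z=tz_j$ and
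$H=\partial_jF$. Multiply by $tz_j$ and sum over $j$. Write
$\mathbf f_t=(f(tz_1),\dots,f(tz_n))$. Since
$z_j/(z_j-z_l)+z_l/(z_l-z_j)=1$, identity \eqref{cas} gives
\begin{equation}\label{forward}
t\,\frac d{dt}\,\E F(\mathbf f_t)=\E(\mathcal L_tF)(\mathbf f_t),\qquad
\mathcal L_t=\theta^{-1}(\mathsf H^2+\mathsf K^2)+t\mathsf D .
\end{equation}
In the time variable $\log t$, the operator $\mathcal L_t$ generates the
Stratonovich system
$$
dM_j=tz_j(1+M_j^2)\,d\log t+\sqrt{2/\theta}\,
\bigl(M_j\circ dW_1+\tfrac12(1-M_j^2)\circ dW_2\bigr),\qquad1\le j\le n,
$$
where $W_1,W_2$ are independent real Brownian motions. We take them independent
of $M$.

Each equation is of Riccati type, so it is solved by a linear $2\times2$
system. In the coordinate $f$, its flow from $t$ to $1$ is therefore a random
M\"obius map $\Phi_j^t$. The noise fields are tangent to the unit circle, and
the drift $2itz_jf\partial_f$ points inward. Hence $\Phi_j^t$ maps the closed
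disc into itself.

The coefficients are smooth on the Riemann sphere. So the function
$$
F_t(f_1,\dots,f_n)=\E F(\Phi_1^t(f_1),\dots,\Phi_n^t(f_n))
$$
is smooth and solves the backward equation
$t\partial_tF_t+\mathcal L_tF_t=0$. By \eqref{forward}, $\E F_t(\mathbf f_t)$ is
constant in $t$. That is,
\begin{equation}\label{dual}
\E F(\mathbf f_1)=\E F\bigl(\Phi_1^t(f(tz_1)),\dots,\Phi_n^t(f(tz_n))\bigr),
\qquad0<t\le1 .
\end{equation}

\subsection{Proof of Theorem \ref{uniq}}
The function $M$ is meromorphic and real on $\R$. So $f$ is holomorphic near
$0$ and $|f(0)|=1$. By rotation invariance, $f(0)=\lim_{t\to0}f(tz_1)$ is
uniform on the circle. Since $\Phi_j^t$ is independent of $f$, Lemma
\ref{mobius} of the Appendix gives, for every $\delta>0$,
$$
\E\bigl|\Phi_j^t(f(tz_j))-\Phi_j^t(f(0))\bigr|\le
C\delta+2\,\mathbb P\bigl(|f(tz_j)-f(0)|>\delta\bigr).
$$
The left side therefore tends to zero as $t\to0$, and \eqref{dual} becomes
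$$
\E F(\mathbf f_1)=\lim_{t\to0}\E F\bigl(\Phi_1^t(\epsilon),\dots,\Phi_n^t(\epsilon)\bigr),
$$
with $\epsilon$ an independent uniform point of the circle. The right side does
not involve the solution $s$. Hence the law of $M$ is unique.

The law of $M$ determines that of $\sum\omega_j\delta_{\lambda_j}$. For
$h\ge0$ with compact support,
$$
\E e^{-\sum\omega_jh(\lambda_j)}=\E\prod_j(1+h(\lambda_j)/\theta)^{-\theta}.
$$
So the Laplace functional of $\sum\delta_{\lambda_j}$ is determined too. The
points determine $s$, because $c=0$ and $s(i\eta)\to i$ in probability. This
proves uniqueness.

For the circular ensemble, $e^{-iz/2}D^\circ(z/N)/D^\circ(0)$ converges in law
to $\zeta_\beta(z)$, uniformly on compact sets \cite[Theorem 2]{VV2}. By
\eqref{cayley}, $s_N$ converges in law to $-\zeta'/\zeta$. This law is a
solution by Proposition \ref{limit} and Remark \ref{circle}. \qed

\section{The bulk scaling limit}

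\subsection{Moving a charge to infinity}
Fix $\gamma\in\R$ and write $e_y=\frac12(\delta_{iy}+\delta_{-iy})$. By
Proposition \ref{limit}, the laws of $s_N$ under $P_N^{\gamma e_1}$ are tight.
Let $P$ be their limit along a subsequence.

If $\nu$ has total mass $\gamma$, then $P_N^\nu$ is the tilt of
$P_N^{\gamma e_1}$ by $\exp\int\log|\xi|\,d\nu$. By \eqref{obsbound} and the
moment bound, the law of $s_N$ under $P_N^\nu$ converges along the same
subsequence to the corresponding tilt $P^\nu$ of $P$. The law $P^\nu$ solves the
loop equations with charge $\nu$. We shall use the charges
$$
\nu(L,\eta)=\gamma(e_1-e_L+e_\eta),\qquad1\le L\le\eta .
$$
Lemma \ref{bounds} applies to all of them with the same constants, and
$P^{\nu(L,L)}=P$.

\begin{lem}\label{move}
Let $A=F(\ell_1,\dots,\ell_n)$ be a real test function with $F$ and $\nabla F$
bounded. For all large $L$ and all $\eta\ge L$,
$$
|\E^{\nu(L,\eta)}A-\E_PA|\le C/L,
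$$
where $C$ does not depend on $L$ or $\eta$.
\end{lem}

\begin{proof}
Since $\partial_\eta\log|\xi(i\eta)|=\Img s(i\eta)$, we have
$$
\partial_\eta\E^{\nu(L,\eta)}A=\gamma\Cov(A,\Img s(i\eta)).
$$
It suffices to show that this covariance is $O(\eta^{-2})$. All estimates below
are in $L^2(P^\nu)$, with $\nu=\nu(L,\eta)$. Adding the loop equations at
$z=\pm i\eta$ for the function $A-\E A$ gives
$$
2\Cov(A,\Rea B_\nu(i\eta))=\E(X_{i\eta}+X_{-i\eta})A .
$$
The right side is $O(\eta^{-2})$, because the terms of order $1/\eta$ in
\eqref{Xz} cancel.

By \eqref{ll},
$$
\Rea\bigl(\theta(s(i\eta)^2+1)+(1-\theta)s'(i\eta)\bigr)
=-2\theta(\Img s(i\eta)-1)+O(\eta^{-2}).
$$
Put $q(y)=y(\Img s(iy)-1)$. For $y\ge1$ we have $q(y)=O(1)$ and $q'(y)=O(1/y)$.
Hence, for $1\le y\le\eta$,
$$
\Rea\int s[i\eta,a]\,e_y(da)
=\frac{\eta\Img s(i\eta)-y\Img s(iy)}{\eta^2-y^2}
=\frac{1+q[\eta,y]}{\eta+y}=\frac1{\eta+y}+O(\eta^{-2}).
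$$
Here we used the bound on $q$ for $y\le\eta/2$ and the bound on $q'$ otherwise.
Thus $\Rea B_\nu(i\eta)$ equals $-2\theta\Img s(i\eta)$ up to a deterministic
term and $O(\eta^{-2})$. This proves the covariance bound.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The laws $P^{\gamma e_\eta}$, $\eta\ge1$, satisfy \eqref{ll} uniformly. For
fixed $z$, the charge term in $B_{\gamma e_\eta}(z)$ is $O(1/\eta)$ in every
$L^p$. So each limit point as $\eta\to\infty$ solves the loop equations without
charges. By Theorem \ref{uniq}, $P^{\gamma e_\eta}$ converges to the law $P_0$
of $-\zeta'/\zeta$.

The law $P^{\nu(L,\eta)}$ is the tilt of $P^{\gamma e_\eta}$ by
$|\xi(iL)|^{-\gamma}$. As $\eta\to\infty$, it therefore converges to the tilt
$P_0^L$ of $P_0$ by the same function. The laws $P_0^L$ inherit the bounds
\eqref{ll}, uniformly in $L$. By Lemma \ref{move}, $P_0^L\to P$ as
$L\to\infty$. So $P$ does not depend on the subsequence, on the potential, or
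on $E$.

Since $k-m$ is even, $\Ob(cf)=|c|^\gamma\Ob(f)$ for real $c\neq0$. Hence
$$
\frac{\langle\Ob(\D_N)\rangle}{\langle|\D_N(i)|^\gamma\rangle}
=\E_N^{\gamma e_1}\Ob(\xi)\longrightarrow\E_P\Ob(\xi)
=\lim_{L\to\infty}\E_{P_0^L}\Ob(\xi).
$$
Both limits are justified by \eqref{obsbound} and the moment bounds. The last
expression is $\F_\beta(\Ob)$. Local uniformity follows from the joint
continuity of $\Ob(\xi)$ in $s$ and in the points. \qed

\section{Asymptotics of the normalization}

\subsection{Partition functions}
\begin{proof}[Proof of Theorem \ref{part}]
Put $m_n(\gamma)=\langle|\D_N(i)|^\gamma\rangle_n$, where $n-N$ is fixed. Let
$\phi\ge0$ be continuous with compact support. Integrating over one particle
$x=E+\lambda/\sigma$ separately gives
\begin{multline*}
C_{n+1}\Bigl\langle|\D_N(i)|^\gamma\sum_j\phi(\lambda_j)\Bigr\rangle_{n+1}\\
=C_n\,\sigma^{-1-\gamma}\int\phi(\lambda)|\lambda-i|^\gamma\,\varpi(x)
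\bigl\langle|\D_N(i)|^\gamma|D(x)|^\beta\bigr\rangle_n\,d\lambda .
\end{multline*}
By (A2),
$\varpi(x)|D(x)|^\beta=\varpi(E)|\D_N(\lambda)|^\beta(1+O(1/N))$. By Theorem
\ref{main}, the integral is asymptotic to $\varpi(E)\,m_n(\gamma+\beta)$ times
a universal constant, which is positive for $\phi\ne0$.

The sum $\sum\phi(\lambda_j)$ is continuous in $s$ and bounded by $C|s(i)|$. So
the average on the left is asymptotic to
$m_{n+1}(\gamma)\,\E_P\sum\phi(\lambda_j)$. The last factor is universal. It is
positive for a suitable $\phi$, since \eqref{ll} forces $s$ to have poles.
Therefore
$$
\frac{m_n(\gamma+\beta)}{m_{n+1}(\gamma)}\sim
\kappa'\,\frac{C_{n+1}}{C_n}\,\frac{\sigma^{1+\gamma}}{\varpi(E)},\qquad
\kappa'=\kappa'(\beta,\gamma)\in(0,\infty).
$$
Iterating upward or downward from $m_n(0)=1$ proves the first assertion.

The $n$-point correlation function of $N$ particles is
\begin{equation}\label{corr}
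\frac{C_{N-n}}{C_N}\prod_{j<l}|x_j-x_l|^\beta\prod_j\varpi(x_j)\,
\Bigl\langle\prod_{j=1}^n|D(x_j)|^\beta\Bigr\rangle_{N-n}.
\end{equation}
After rescaling, it converges locally uniformly by the first assertion and
Theorem \ref{main}. The point process converges to $\Sine_\beta$, and its counts
in compact sets have bounded moments. This identifies the limit.
\end{proof}

\subsection{Orthogonal and symplectic ensembles}
We use two results of Ref.~\cite{BS}, both for the Gaussian weight and with $N$
even if $\beta=1$.
\begin{itemize}
\item (Theorem 1.2.1 there.) With $n=N+pS$, the average of
$\prod d(z_j)/\prod d(w_j)$ equals $(C_n/C_N)\,\Pi(z,w)\Pf W$. The
skew-symmetric matrix $W$ has entries
\begin{gather*}
W(z,z')=\frac{C_{n-p}}{C_n}(z-z')\langle d(z)d(z')\rangle_{n-p},\qquad
W(z,w)=\frac{\langle d(z)/d(w)\rangle_n}{z-w},\\
W(w,w')=\frac{C_{n+p}}{C_n}(w-w')\Bigl\langle\frac1{d(w)d(w')}\Bigr\rangle_{n+p}.
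\end{gather*}
\item (Theorem 1.3.1 there.) At $E=0$ and on the scale $\tau$, this average
converges to $\Pi(z,w)\Pf\Sk$ after division by positive numbers that depend
only on $N$ and $S$. These numbers equal $1$ for
$S=0$.\footnote{For $GOE(2N)$ and $GSE(N)$ in the conventions of
Ref.~\cite{BS}, the scale is $\tau=2\sqrt N$; it is printed as $\sqrt{2N}$ in
their statement. We recompute the normalizing constants here.}
\end{itemize}

\begin{proof}[Proof of Corollary \ref{pf}]
The observable has degree $\beta pS$. By Theorems \ref{main} and \ref{part},
the left side has a universal limit. By the second result above, this limit is
$c_S\,\Pi\Pf\Sk$, with $c_S>0$ and $c_0=1$.

Insert the two-point limits into the first result. After rescaling rows and
columns, the three kinds of entries tend to $c_1\Sk(z,z')$, $\Sk(z,w)$ and
$c_{-1}\Sk(w,w')$. The case $k=m=2$ gives $c_1c_{-1}=1$. The general case then
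gives $c_S=c_1^S$.

To find $c_1$, take $k=2$, $m=0$ and let $z_1,z_2\to0$. For $\beta=4$, formula
\eqref{corr} for one point and the intensity $1/\pi$ show that the left side
tends to $1/\pi$. For $\beta=1$, formula \eqref{corr} for two points shows that
it tends to $1/(3\pi)$, because the pair correlation of $\Sine_1$ at distance
$r\to0$ is asymptotic to $r/(6\pi)$ \cite{F}. In both cases this is the value of
$\Sk(z_1,z_2)/(z_1-z_2)$ at the origin. So $c_1=1$.
\end{proof}

\subsection{One-cut potentials: macroscopic distances}
From now on $V$ is as in Theorem \ref{onecut}, and $z$ is not rescaled. Put
\begin{gather*}
G(z)=\sum_j\frac1{x_j-z},\qquad Y=G-NG_\mu,\qquad b=2G_\mu+V'=2r\sqrt{z^2-1},\\
Z(\eta)=\log|D(E+i\eta)|-NU(E+i\eta),\qquad
\Psi_N(\eta)=\log\langle e^{\gamma Z(\eta)}\rangle .
\end{gather*}
We use Johansson's theorem \cite[Theorem 2.4]{J2}. Let $h$ be smooth and real,
with bounded derivative and at most logarithmic growth. Let $h_k$ be its
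Chebyshev coefficients on $[-1,1]$. Then
\begin{equation}\label{joh}
\log\Bigl\langle\exp\Bigl(\sum_jh(x_j)-N\int h\,d\mu\Bigr)\Bigr\rangle
\longrightarrow\int h\,d\mu_1+\frac1{4\beta}\sum_{k\ge1}kh_k^2 .
\end{equation}
Here $\mu_1$ is a signed measure on $[-1,1]$ of total mass zero. Its Stieltjes
transform $G_1$ solves the linearized loop equation, which says that
$\theta bG_1+(1-\theta)G_\mu'$ is a real polynomial.

On the cut $b=2\pi i\rho$, so
$\Rea G_1(x+i0)=-(1/\beta-1/2)\rho'(x)/\rho(x)$. Thus the logarithmic potential
of $\mu_1$ on $(-1,1)$ is $(1/\beta-1/2)\log\rho$ plus a constant. Its average
against the arcsine law is zero, because that law has constant potential on
$[-1,1]$. So this potential is the function $\mathfrak m$.

For $h=\log|z-\cdot|$ with $z=(J+J^{-1})/2$ and $|J|<1$, we have
$h_k=-2\Rea J^k/k$. Hence
$\sum kh_k^2=-2\log\bigl((1-|J|^2)|1-J^2|\bigr)$. For $z=E+i\eta$ the argument
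of this logarithm is asymptotic to $4\eta$. Therefore
\begin{equation}\label{macro}
\lim_{N\to\infty}\Psi_N(\eta)=\gamma\,\mathfrak m(E)-\frac{\gamma^2}{2\beta}\log(4\eta)+o(1),
\qquad\eta\downarrow0 .
\end{equation}

\subsection{One-cut potentials: intermediate distances}
\begin{lem}\label{bridge}
There are $\eta_0\in(0,1/2)$ and $C$ such that for large $N$ and
$1/N\le\eta\le\eta_0$,
$$
\Bigl|\Psi_N'(\eta)+\frac{\gamma^2}{2\beta\eta}\Bigr|\le
C\Bigl(\log\frac1\eta+\frac1{N\eta^2}\Bigr).
$$
\end{lem}

\begin{proof}
Let $a=E+i\eta$. Write $\E$ and $\|\cdot\|_2$ for the ensemble tilted by
$|D(a)|^\gamma$. Let $|z-E|\le2\eta_0$ and $y=\Img z\ge1/(2N)$. Integrate by
parts as in \eqref{ibp}, with $g=\chi/(x-z)$, where now $\chi\in C_c^\infty(\R)$
equals $1$ on $[-2,2]$. Using $G_\mu^2+V'G_\mu+\int V'[x,z]\,d\mu=0$, we obtain
$\E[\sum g(x_j)\partial_{x_j}A]=\E[\mathcal BA]$ with
\begin{equation}\label{macroloop}
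\mathcal B=\theta Y(Y+Nb)+(1-\theta)G'-\tfrac\gamma2\bigl(G[z,a]+G[z,\bar a]\bigr)+NR .
\end{equation}
The remainder $R$ is the centered linear statistic of
$\theta\chi(x)V'[x,z]$, plus terms bounded by $C(1+\#\{j:|x_j|>2\})$. Hence
$$
|R|\le C\Xi,\qquad\Xi=1+\sum_k\Bigl|\sum_jf_k(x_j)-N\int f_k\,d\mu\Bigr|,
$$
for finitely many fixed bounded smooth functions $f_k$. They are the functions
$\chi x^k$ with $k<\deg V$, and one nonnegative function that equals $0$ on
$[-1,1]$ and $1$ outside $[-2,2]$. Note that $\Xi\le CN$.

\emph{Step 1: a second moment bound.} Put $Q=Y(Y+Nb)$ and let $\Lambda$ be the
largest of $N$, $\|G(z)\|_2$ and $\|G(a)\|_2$. Lemma \ref{holder} with $p=1$ and
\eqref{elem} give
$$
\|Q\|_2\le C(\Lambda/y+N\|\Xi\|_2).
$$
This holds at $a$ as well, and $|G|^2\le2|Q|+CN^2$. So
$\Lambda^2\le C(N\Lambda+N^2)$, that is, $\Lambda\le CN$. If $\eta_0$ is small,
then $\Img(Y+Nb)\ge N\Img(G_\mu+V')\ge cN$. Hence
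$\|Y\|_2\le C(1/y+\|\Xi\|_2)$. As $\Xi^2\le CN\Xi$, we conclude that
\begin{equation}\label{Ysq}
N^{-1}\|Y(z)\|_2^2\le C\bigl(N^{-1}y^{-2}+\E\Xi\bigr).
\end{equation}
Taking $A=1$ in \eqref{macroloop} and using $|b|\ge c$, we also get
\begin{equation}\label{Ymean}
|\E Y(z)|\le C(1/y+\E\Xi).
\end{equation}

\emph{Step 2: a bound for $\E\Xi$.} Put $\Xi'=\Xi+|Z(\eta_0)|$. By \eqref{joh},
$\langle e^{K\Xi'}\rangle$ is bounded for every fixed $K$. Let $\mathcal H$ be
the relative entropy of the tilted ensemble with respect to the original one.
By Jensen's inequality,
$$
\mathcal H=\gamma\,\E Z(\eta)-\Psi_N(\eta)\le\gamma\bigl(\E Z(\eta)-\langle Z(\eta)\rangle\bigr).
$$
Now $Z(\eta)=Z(\eta_0)-\int_\eta^{\eta_0}\Img Y(E+iy)\,dy$. Using \eqref{Ymean},
and its case $\gamma=0$, we find $\mathcal H\le C_1(\log(1/\eta)+\E\Xi')$. The
entropy inequality
$$
K\,\E\Xi'\le\mathcal H+\log\langle e^{K\Xi'}\rangle
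$$
with $K=2C_1$ then gives $\E\Xi\le C\log(1/\eta)$.

\emph{Step 3: the derivative.} Take $A=1$ and $z=a$ in \eqref{macroloop}, and
divide by $N$. The derivative $G_\mu'$ is bounded near $E$, and
$G[a,\bar a]=\Img G(a)/\eta$. By Cauchy's formula and \eqref{Ysq}, the terms
$Y^2/N$, $Y'/N$ and $\Img Y/(N\eta)$ all have expectation
$O(N^{-1}\eta^{-2}+\E\Xi)$. So
$$
\theta\,b(a)\,\E Y(a)=\frac{\gamma\Img G_\mu(a)}{2\eta}
+O\Bigl(\frac1{N\eta^2}+\log\frac1\eta\Bigr).
$$
Here $b(a)=2\pi i\rho(E)+O(\eta)$ and $\Img G_\mu(a)=\pi\rho(E)+O(\eta)$. Since
$\Psi_N'(\eta)=\gamma\Img\E Y(a)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{onecut}}
Fix a large $L$. Integrate Lemma \ref{bridge} from $L/\sigma$ to a fixed
$\eta$, let $N\to\infty$, and then let $\eta\to0$. By \eqref{macro},
$$
\limsup_{N\to\infty}\Bigl|\Psi_N(L/\sigma)-\gamma\,\mathfrak m(E)
+\frac{\gamma^2}{2\beta}\log\frac{4L}\sigma\Bigr|\le\frac CL .
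$$
Also $N(U(E+iL/\sigma)-U(E))\to L$. By Theorem \ref{main}, all limit points of
$\langle|\D_N(i)|^\gamma\rangle/\mathcal N_N$ lie within a factor $e^{\pm C/L}$
of the positive number
$$
e^{\gamma L}(4L)^{-\gamma^2/2\beta}\big/\,\F_\beta\bigl(|f(iL)|^\gamma\bigr).
$$
Since $L$ is arbitrary, the sequence converges to a positive finite limit. This
limit $c_\beta(\gamma)$ is also the limit of the displayed numbers as
$L\to\infty$, so it is universal. For $\gamma\ge0$, the left side of \eqref{FH}
is therefore $c_\beta(\gamma)\,\F_\beta(|f(0)|^\gamma)$.

To evaluate this number, we run the same argument for the circular ensemble of
Remark \ref{circle}, with $Z(\eta)=\log|D^\circ(\vartheta)|$ and
$\tan(\vartheta/2)=i\eta$. By \eqref{cayley} we again have
$Z'(\eta)=\Img Y(i\eta)$. Two inputs change.
\begin{itemize}
\item In \eqref{macroloop} no cutoff is needed, since $V'[x,z]$ is a
combination of the bounded functions $(x\pm i)^{-1}$. The bounded power of
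$1+x^2$ left over in the tilted weight adds $O(1+|G|/N)$ to $R$. This is
absorbed in $\Lambda/y$ in Step 1 and is $O(1)$ in $L^2$ afterwards.
\item Formula \eqref{joh} is replaced by its circular analogue \cite{J1,La}: for
smooth real $h$ of mean zero, $\log\langle\exp\sum h(\vartheta_j)\rangle$ tends
to $(2/\beta)\sum_{k\ge1}k|\hat h_k|^2$. This gives
$\Psi_N(\eta)\to-(\gamma^2/2\beta)\log(4\eta/(1+\eta)^2)$, which is
\eqref{macro} with $\mathfrak m=0$.
\end{itemize}
We conclude that
$N^{-\gamma^2/2\beta}\langle|D^\circ(0)|^\gamma\rangle\to
c_\beta(\gamma)\,\F_\beta(|f(0)|^\gamma)$. By the Morris integral \cite{F},
$\langle|D^\circ(0)|^\gamma\rangle$ is the product in \eqref{FH} with $n=N$.
\qed

\section{Appendix. Two elementary inequalities}

\subsection{A consequence of H\"older's inequality}
\begin{lem}\label{holder}
Let $p\ge1$ be an integer and $X$ a derivation. Suppose that
$\theta\,\E[QA]=\E[TA+XA]$ for $A=Q^{p-1}\bar Q^p$, and that the norms below are
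finite. Then
$$
\|Q\|_{2p}\le\theta^{-1}\|T\|_{2p}
+\bigl(p\,\theta^{-1}\bigl\||XQ|+|X\bar Q|\bigr\|_p\bigr)^{1/2}.
$$
\end{lem}

\begin{proof}
We have $|XA|\le p|Q|^{2p-2}(|XQ|+|X\bar Q|)$. H\"older's inequality gives
$$
\theta\|Q\|_{2p}^2\le\|T\|_{2p}\|Q\|_{2p}+p\,\bigl\||XQ|+|X\bar Q|\bigr\|_p ,
$$
and solving this quadratic inequality proves the lemma.
\end{proof}

\subsection{M\"obius maps of the disc}
\begin{lem}\label{mobius}
Let $\Phi$ be a M\"obius map of the closed unit disc into itself, and let
$\epsilon$ be uniform on the unit circle. With an absolute constant $C$,
$$
\E\sup\bigl\{|\Phi(w)-\Phi(\epsilon)|:\ |w|\le1,\ |w-\epsilon|\le\delta\bigr\}\le C\delta .
$$
\end{lem}

\begin{proof}
The image of the circle has length at most $2\pi$, so
$\E|\Phi'(\epsilon)|\le1$. This settles the affine case. Otherwise let $w_0$ be
the pole of $\Phi$. If $|\epsilon-w_0|\ge2\delta$, then
$$
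|\Phi(w)-\Phi(\epsilon)|=|\Phi'(\epsilon)|\,|w-\epsilon|\,
\frac{|\epsilon-w_0|}{|w-w_0|}\le2\delta\,|\Phi'(\epsilon)| .
$$
The complementary event has probability at most $C\delta$, and on it the
supremum is at most $2$.
\end{proof}

\end{document}
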